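\documentclass[reqno,12pt]{amsart}
\usepackage[left=1.2in, right=1.2in, top=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm, times}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks[4]
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\HH}{\mathbb H}
\newcommand{\sA}{\mathsf A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title[Nonexistence for the $\sigma_k$-Yamabe problem]{Nonexistence for the $\sigma_k$-Yamabe problem near the round sphere}
\author{Claude}
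\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C18, 53C21, 35J60}
\keywords{$\sigma_k$-Yamabe problem, nonexistence, divergence structure}

\begin{document}

\begin{abstract}
For every $k\ge3$ and every sufficiently large $n$, we construct metrics on $\Sn$ whose conformal classes contain no metric of constant $\sigma_k$-curvature. They are smooth away from one point and arbitrarily close to the round metric in $C^{[n/5]}$. The obstruction is a cubic term created by the loss of divergence structure, and it is absent for $k\le 2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge3$. By the work of Yamabe \cite{Y}, Trudinger \cite{T}, Aubin \cite{A} and Schoen \cite{S}, some metric conformal to $g$ has constant scalar curvature. The scalar curvature is a multiple of the trace of the Schouten endomorphism
\[
A_g=\frac1{n-2}\,g^{-1}\Big(Ric_g-\frac{R_g}{2(n-1)}\,g\Big).
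\]
Let $\sigma_k(g)$ be the $k$-th elementary symmetric function of the eigenvalues of $A_g$, and let $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. The metric is called admissible if $A_g\in\Gamma_k$ everywhere. The $\sigma_k$-Yamabe problem, which goes back to Viaclovsky \cite{V}, asks whether for admissible $g$ one can always solve
\begin{equation}\label{eq}
\sigma_k(e^{2u}g)=2^{-k}\binom nk,\qquad A_{e^{2u}g}\in\Gamma_k .
\end{equation}

The answer is yes for $k=2$, by Chang--Gursky--Yang \cite{CGY}, Ge--Wang \cite{GeW} and Sheng--Trudinger--Wang \cite{STW}. It is yes for locally conformally flat (lcf) manifolds, by Guan--Wang \cite{GW1} and Li--Li \cite{LL1,LL2}. It is also yes for $k\ge n/2$, by Gursky--Viaclovsky \cite{GV}, Trudinger--Wang \cite{TW} and Li--Nguyen \cite{LN}. These works leave open the range $3\le k<n/2$ on manifolds which are not lcf. In high dimensions the set of solutions may be noncompact, as Brendle \cite{B} showed for $k=1$ and Deng--Lu--Wei \cite{DLW} for $k=2$.

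In the lcf case the operator has a divergence structure, which Ma--Wu \cite{MW} used to develop the $\sigma_k$-Yamabe measure. For $k\ge3$ this structure is lost outside the lcf class, and Branson--Gover \cite{BG} showed that the equation is then not variational. In this paper we prove that, for each $k\ge3$, existence is lost as well.

\begin{theorem}\label{main}
Let $n\ge10^4$ and $3\le k\le n/250$. Every $C^{[n/5]}$ neighborhood of the round metric on $\Sn$ contains a metric $g$ such that
\begin{itemize}
\item $g$ is of class $C^{[n/5]}$ on $\Sn$, and of class $C^\infty$ outside one point;
\item there is no $u\in C^2(\Sn)$ for which $\sigma_k(e^{2u}g)$ is constant.
\end{itemize}
\end{theorem}

Metrics near the round one have $A_g>0$, so they are admissible. Thus for every $k\ge3$ and every finite $r$, the $\sigma_k$-Yamabe problem has a negative answer for $C^r$ metrics in all large dimensions. Our metric is not $C^\infty$ at the exceptional point, and we do not decide whether a $C^\infty$ example exists for these $(n,k)$. For smooth metrics we obtain that not even one solution can be bounded in terms of $[n/5]$ derivatives of the metric; see Corollary \ref{cor}. The numerical constants are not optimized.

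Let us explain the mechanism. The round metrics in the standard conformal class form a hyperbolic space $\HH$. After a perturbation $h$ of the conformal class, \eqref{eq} reduces formally to finding a zero of a vector field
\[
V=\nabla E+V_3+\cdots\qquad\text{on }\HH ,
\]
where $E\ge0$ is quadratic in $h$ and $V_3$ is cubic. The function $E$ has a maximum, and in a variational problem this produces a solution. The new observation is that, when $h$ is a rapidly oscillating wave, $V_3$ contains a drift which is not a gradient. Its coefficient is a multiple of $\binom{n-3}{k-3}$, and its direction can be prescribed through the phases of the wave. The drift is much smaller than a typical value of $\nabla E$. We therefore arrange that $E$ is almost critical along a very long tube going from its maximum to infinity, in the spirit of Whitney's example \cite{W}. The drift then pushes the zero of $V$ out along the tube.

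The paper is organized as follows. In Section 2 we define $V$ and compute the drift. In Section 3 we compare an arbitrary concentrating solution with the reduced problem, using only the maximum principle. The metric is constructed in Section 4, and in Section 5 we bound $|V|$ from below. In Section 6 we exclude solutions with one or several bubbles and prove Theorem \ref{main}.

From now on $n,k$ are as in Theorem \ref{main}. In statements about sequences we suppress the index and pass to subsequences freely. The positive constants $c,C$ do not depend on the index, and $X\asymp Y$ means $cY\le X\le CY$. We write $\la x\ra=(1+|x|^2)^{1/2}$, and we fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[\frac34,\infty)$.

\section{The reduced vector field}

In this section we define $V$ and study its quadratic and cubic parts. For the Yamabe equation this type of reduction was used by Ambrosetti--Malchiodi \cite{AM} and Brendle \cite{B}.

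We view $\Sn=\R^n\cup\{\infty\}$ as the boundary of the hyperbolic space $\HH=\{z=(\xi,\lambda):\xi\in\R^n,\ \lambda>0\}$, and put
\[
v_z=\frac{\lambda^2+|x-\xi|^2}{2\lambda},\qquad g_z=v_z^{-2}|dx|^2,\qquad \theta=-\nabla_z\log v_z .
\]
The map $x\mapsto\theta$ identifies $(\Sn,g_z)$ with the unit sphere of $T_z\HH$. Its components span the kernel of $\Delta+n$. A \emph{perturbation} is a field $h$ of symmetric trace-free endomorphisms, and $g_{z,h}=g_z(e^h\cdot,\cdot)$. We write $\|\cdot\|_t$ for the norm of $W^{2,t}(\Sn,g_z)$. Integrals without $dx$ refer to $g_z$. Recall that
\begin{gather}
e^{2u}A_{e^{2u}g}=A_g+\cM_g(u),\qquad \cM_g(u)=-\nabla^2u+\nabla u\otimes du-\tfrac12|\nabla u|^2I,\label{conf}\\
\sigma_k(\tfrac12I+\sA)=\sum_{j=0}^kc_j\sigma_j(\sA),\qquad c_j=2^{j-k}\binom{n-j}{k-j}.\label{cj}
\end{gather}

\begin{lemma}\label{LS}
Fix a hemisphere $S^+$ of $g_z$. If $\|h\|_{C^3(g_z)}$ is small, there is a unique small pair $(\phi,V)\in C^{2,1/2}(\Sn)\times T_z\HH$ such that
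\begin{equation}\label{red}
\sigma_k(e^{2\phi}g_{z,h})=c_0-\la V,\theta\ra,\qquad \int_{S^+}\phi\,\theta=0 .
\end{equation}
It satisfies $\|\phi\|_{C^2}\le C\|h\|_{C^3}$ and
\[
|V-V_2(h)|\le C\|h\|_3^3,\qquad |V-V_2(h)-V_3(h)|\le C\|h\|_4^4 .
\]
Here $V_2$ is quadratic, with bilinear form bounded on $W^{2,t}\times W^{2,t/(t-1)}$ for $1<t<\infty$, and $V_3$ is a bounded cubic form on $W^{2,3}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LS}]
The equation has the form
\[
-c_1(\Delta+n)\phi+\la V,\theta\ra=-\frac{c_1}{2(n-1)}\dv^2h+\mathcal N,
\]
where $\mathcal N$ is a smooth function of the $2$-jets of $\phi$ and $h$ that vanishes to second order. Under the constraint on $\phi$, the left side is an isomorphism onto $C^{0,1/2}$ and onto $L^t$. The implicit function theorem gives $(\phi,V)$, and the $L^t$ estimate gives $\|\phi\|_t\le C\|h\|_t$. Let $\phi_j,V_j$ be the terms of degree $j$ in $h$. Two more applications of the $L^t$ estimate give
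\[
\|\phi-\phi_1\|_t\le C\|h\|_{2t}^2,\qquad \|\phi-\phi_1-\phi_2\|_t\le C\|h\|_{3t}^3 .
\]
Since $h$ is trace-free, $\int\theta\dv^2h=0$. Hence $V$ is a constant multiple of $\int\mathcal N\theta$, and the remaining assertions follow from H\"older's inequality.
\end{proof}

We expand by degree in $h$:
\[
A_{g_{z,h}}=\tfrac12I+B_1+B_2+\cdots,\qquad A_{e^{2\phi}g_{z,h}}=\tfrac12I+\sA_1+\sA_2+\cdots .
\]
Then $\sA_1=B_1-\nabla^2\phi_1-\phi_1I$ and $(\Delta+n)\phi_1=\tr B_1=\frac1{2(n-1)}\dv^2h$. Define
\begin{equation}\label{Q}
Q_z(h)=\int\la\sA_1,h\ra=\int\la B_1,h\ra+\frac1{2(n-1)}\int\dv^2h\,(-\Delta-n)^{-1}\dv^2h .
\end{equation}
This is a smooth family of bounded quadratic forms on $W^{1,2}$. Decompose $h$ into the trace-free part of a Lie derivative of $g_z$ and a divergence-free part $h^{TT}$. The first part does not contribute to $\sA_1$, and $\sA_1=\frac1{2(n-2)}(2-\Delta)h^{TT}$. So $h\mapsto\sA_1$ is symmetric and $Q_z\ge0$.

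Let $W'(h)$ denote the linearized Weyl tensor of $h$ at the Euclidean metric.

\begin{lemma}\label{grad}
There are constants $\alpha,\beta>0$ such that $V_2(h)=\nabla_zE_z(h)$, where
\[
E_z(h)=\alpha\int_{\R^n}|W'(h)|^2v_z^{4-n}\,dx+\beta\,Q_z(h).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{grad}]
We may assume that $h$ is smooth. As in the Kazdan--Warner identity of Guo--Han--Li \cite{GHL}, we use the Lovelock tensor
\[
\mathcal G^i_j=c\,\delta^{i\,i_1\cdots i_{2k}}_{j\,j_1\cdots j_{2k}}R_{i_1i_2}{}^{j_1j_2}\cdots R_{i_{2k-1}i_{2k}}{}^{j_{2k-1}j_{2k}},
\]
which is divergence-free for every metric \cite{Lo}. Choose $c$ so that $\mathcal G$ is the $k$-th Newton tensor of $A$ when $W=0$. There is no nonzero invariant linear map from Weyl tensors to scalars or to symmetric $2$-tensors. Also, the complete contraction of $W\otimes W$ with the Kronecker symbol is a positive multiple of $|W|^2$. Therefore near $A=\frac12I$, $W=0$ we have
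\[
\tr\mathcal G=(n-k)\sigma_k+\alpha'|W|^2+O_3,\qquad \mathring{\mathcal G}=-\beta'\mathring A+O_2 ,
\]
where $\alpha',\beta'>0$, the ring denotes the trace-free part, and $O_j$ denotes terms of order at least $j$.

Given $\zeta\in T_z\HH$, take a conformal Killing field $Y$ of $g_z$ with $\dv Y=n\la\zeta,\theta\ra$. For $g=e^{2\phi}g_{z,h}$ we have $\int\la\mathcal G,\mathcal L_Yg\ra\,dv_g=0$. The terms of degree two in this identity are
\[
(n-k)\int\la V_2,\theta\ra\la\zeta,\theta\ra=\alpha'\int|W'(h)|^2\la\zeta,\theta\ra v_z^{4-n}dx-\frac{\beta'}2\int\la\sA_1,\mathcal L_Yh\ra .
\]
Now $\partial_\zeta v_z^{4-n}=(n-4)\la\zeta,\theta\ra v_z^{4-n}$. Moreover $Q_z(h)$ is unchanged when both $g_z$ and $h$ are pulled back by the flow of $Y$, so $\partial_\zeta Q_z(h)=-2\int\la\sA_1,\mathcal L_Yh\ra$. The lemma follows.
\end{proof}

Next we introduce the waves. Put $q=[n/10]$ and $p=n-q$, and write $x=(y,x')$, $\xi=(\bar\xi,\xi')$ in $\R^p\times\R^q$. A Latin square gives $[q/3]^2\ge2p$ edge-disjoint triangles in the complete graph on $q$ vertices. To an edge $\{a,b\}$ we attach the matrix $e_a\otimes e_b+e_b\otimes e_a$ on $\R^q$, extended by zero to $\R^n$. For each $1\le j\le p$ we reserve two of the triangles, with matrices $S_{jl}$ and $S'_{jl}$, $l=1,2,3$, and set
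\[
G_j(t,\vartheta)=\sum_{l=1}^3\big[\cos(\nu_lt+\vartheta)S_{jl}+\sin(\nu_lt+\vartheta)S'_{jl}\big],\qquad(\nu_1,\nu_2,\nu_3)=(1,1,-2).
\]
Dots will denote $t$-derivatives. The $6p$ matrices are trace-free and mutually orthogonal, so $|\ddot G_j|$ is constant and $\la\ddot G_j,\dot G_j\ra=0$. The trace of a product of three of them is $1$ if the edges form a triangle, and $0$ otherwise. Summing $\nu_a^2\nu_b^2\nu_c$ over the permutations of $(1,2,3)$ gives $12$. Hence the mean value in $t$ of $\tr(\ddot G_j^2\dot G_j)$ is
\begin{equation}\label{kappa}
\kappa(\vartheta)=-3(\cos3\vartheta+\sin3\vartheta).
\end{equation}

Every $O(q)$-invariant bilinear form on trace-free symmetric matrices is a multiple of the inner product. This has two consequences.
\begin{itemize}
\item[(O1)] If $\partial^2h=\sum_jdy_j^2\otimes\ddot G_j$ at a point, then $|W'(h)|^2=\alpha_*$ there, for a constant $\alpha_*>0$.
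\item[(O2)] Let $\xi'=0$ and $h=\sum(\operatorname{Re}\psi_{jl}\,S_{jl}+\operatorname{Im}\psi_{jl}\,S'_{jl})$, with complex functions $\psi_{jl}(y,|x'|)$. Then $E_z(h)$ and $Q_z(h)$ are sums of Hermitian forms in the individual $\psi_{jl}$. In particular they do not change if each $\psi_{jl}$ is multiplied by a constant of modulus one.
\end{itemize}

\begin{lemma}\label{mono}
Let $H=\sum_jG_j(\tau y_j+t_j,\vartheta_j)$, where $\tau>0$, $t_j$ and $\vartheta_j$ are constants. Then $\partial_\lambda E_z(H)>0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{mono}]
By (O1) the Weyl term is a positive multiple of $\lambda^4$. By (O2) and scaling, it remains to show that
\[
Q(\tau)=Q_{(0,1)}(S\cos\tau y_1)+Q_{(0,1)}(S\sin\tau y_1),\qquad S(x,x)=2x_1'x_2',
\]
is nondecreasing for $\tau\ge0$. For these perturbations, the double divergence with respect to $g_{(0,1)}$ is $\dv^2h=n(n-1)h(x,x)$. It is odd in $x_1'$ and in $x_2'$. On such functions $(-\Delta-n)^{-1}$ is the Dirichlet Green operator of $\{x_1'>0,\ x_2'>0\}$. Its kernel is positive, because the first eigenvalue of this domain is $2(n+1)>n$. So \eqref{Q} gives
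\[
Q(\tau)=C_0+C_1\tau^2+\iint K(x,\tilde x)\cos\big(\tau(y_1-\tilde y_1)\big),
\]
where $C_0,C_1$ are real numbers and $K\ge0$ has finite second moments. Hence $Q''(\tau)\ge Q''(0)$. A constant $h$ is the trace-free part of a Lie derivative, so $Q(0)=0$. Since $Q\ge0$, we get $Q''(0)\ge0$. Thus $Q$ is even and convex.
\end{proof}

For a small $\eta>0$ and constants $t_j,\vartheta_j$, our basic profile is
\begin{equation}\label{profile}
H_\eta=\eta^2\la x'\ra^{-3}\sum_{j=1}^pG_j(y_j/\eta+t_j,\vartheta_j).
\end{equation}

\begin{lemma}\label{ridge}
As $\eta\to0$, $E_z(H_\eta)$ converges in $C^\infty_{loc}(\HH)$, uniformly in $t_j,\vartheta_j$, to $\alpha\alpha_*F_0(z)$, where $F_0(z)=\int\la x'\ra^{-6}v_z^{4-n}dx$. As a function of $(\xi',\lambda)$, $F_0$ has exactly one critical point $(0,\lambda_0)$, and it is nondegenerate.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{ridge}]
The convergence follows from (O1) and $\|H_\eta\|_{W^{1,2}}=O(\eta)$. In $\xi'$, the function $F_0$ is a convolution of two strictly radially decreasing functions. So its only critical point is $\xi'=0$, where the Hessian in $\xi'$ is negative definite. Next, $F_0(0,e^\tau)=ce^{4\tau}\int_{\R}f_1(\tau+s)f_2(s)\,ds$ with
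\[
f_1(s)=(1+e^{2s})^{-3},\qquad f_2(s)=e^{qs}(1+e^{2s})^{4+p/2-n}.
\]
After integration by parts, $-\partial_\tau^2\log F_0$ is the covariance of $(\log f_1)'(\tau+s)$ and $(\log f_2)'(s)$ for the probability measure proportional to $f_1(\tau+s)f_2(s)\,ds$. Both functions are strictly decreasing, so the covariance is positive. Finally, $F_0(0,\lambda)\to0$ both as $\lambda\to0$ and as $\lambda\to\infty$.
\end{proof}

The next lemma is the place where $k\ge3$ is essential.

\begin{lemma}\label{drift}
There is a continuous function $\gamma>0$ on $\HH$ such that
\[
\la V_3(H_\eta),\partial_{\xi_j}\ra=-\eta\,\gamma(z)\,\kappa(\vartheta_j)+O(\eta^2),\qquad 1\le j\le p.
\]
The error is locally uniform in $z$, and uniform in $S^+$ and in the phases.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{drift}]
Write $h=H_\eta$ and $v=v_z$. We have $|\nabla^ih|_{g_z}\le C\eta^{2-i}\la x\ra^{2i}$. Since $n\ge10^4$, this is bounded by $C\eta^{2-i}$ in $L^{100}(g_z)$ for $i\le2$, which justifies all products below.

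Each monomial of $B_2$ and $B_3$ has at least two factors of $h$ and at most two derivatives, so $B_2,B_3=O(\eta^2)$. The tensor $h$ has only $x'$-indices and oscillates only in $y$, so $\dv h$ and $\dv^2h$ are $O(\eta^2)$. Hence $\phi_1=O(\eta^2)$ with two derivatives. From \eqref{conf} we get $\tr\sA_1=0$ and
\begin{gather*}
\sA_1=B_1+O(\eta^2),\qquad \sA_2=-\nabla^2\phi_2-\phi_2I+O(\eta^2),\\
\tr\sA_3=-(\Delta+n)\phi_3+O(\eta^2).
\end{gather*}
For $\bar g=e^h$ we have $A_{v^{-2}\bar g}=v^2A_{\bar g}+v\bar\nabla^2v-\frac12|\bar\nabla v|^2I$. We linearize this formula. The $yy$ block of $B_1$ is $O(\eta^2)$, the mixed block is $O(\eta)$, and the $x'x'$ block is
\begin{equation}\label{B1}
\la x'\ra^{-3}\Big(-\frac{v^2}{2(n-2)}\sum_i\ddot G_i+\frac{\eta v}2\sum_iv_i\dot G_i\Big)+O(\eta^2),\qquad v_i=\partial_{y_i}v .
\end{equation}
In particular $|\sA_1|^2=c\la x'\ra^{-6}v^4+O(\eta^2)$.

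By \eqref{cj}, the terms of degree two and three in \eqref{red} are
\begin{gather*}
c_1\tr\sA_2-\tfrac{c_2}2|\sA_1|^2=-\la V_2,\theta\ra,\\
c_1\tr\sA_3-c_2\tr(\sA_1\sA_2)+\tfrac{c_3}3\tr\sA_1^3=-\la V_3,\theta\ra .
\end{gather*}
The first equation shows that $\phi_2$ differs by $O(\eta^2)$ in $W^{2,2}$ from a function bounded in $W^{4,2}$. Multiply the second equation by $\la\theta,\partial_{\xi_j}\ra=v_j/v$ and integrate. The first term contributes $O(\eta^2)$. So does the second, after the derivatives in $B_1$ are moved off $h$. In the third term we insert \eqref{B1}. The part of $\tr\sA_1^3$ with nonzero frequency contributes $O(\eta^2)$. By \eqref{kappa}, the part with frequency zero is
\[
\la x'\ra^{-9}\Big(\mathrm{const}\cdot v^6+\frac{3\eta\,v^5}{8(n-2)^2}\sum_i\kappa(\vartheta_i)v_i\Big)+O(\eta^2).
\]
By parity in $y_j-\xi_j$, only the term with $i=j$ survives the integration. This proves the lemma, with
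\[
\gamma(z)=\frac{(n+1)\,c_3}{8(n-2)^2|\Sn|}\int\la x'\ra^{-9}v^{4-n}v_1^2\,dx>0 .\qedhere
\]
\end{proof}

\section{Comparison with the reduced problem}

In this section we consider a solution which is close to a round metric away from a point $\omega$. Nothing is assumed near $\omega$, where the equation may degenerate and other bubbles may be present. The radial barriers are related to those of Li--Nguyen \cite{LN}. Dividing by the size of the error and passing to a limit is a device of Chen--Lin \cite{CL} and Marques \cite{M}.

We work on the unit sphere $(\Sn,g_z)$. Let $r$ be the distance to $\omega$, and take $S^+=\{r>\pi/2\}$. The function $f=(\sigma_k/c_0)^{1/k}$ is concave and homogeneous of degree one on $\Gamma_k$, and $f(\frac12I)=1$.

\begin{proposition}\label{comp}
Let $r_*\to0$ and let $h\to0$ in $C^3(\Sn)$. Suppose that $e^{2u}g_{z,h}$ satisfies \eqref{eq} on $\{r\ge r_*\}$, that $u\to0$ in $C^2_{loc}(\Sn\setminus\{\omega\})$, and that $\int_{S^+}u\,\theta=0$. Let $V$ be given by Lemma \ref{LS}, and put $\varepsilon=r_*^{0.95n}$. Then along a subsequence:
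\begin{itemize}
\item[(i)] Either $|V|\le C\varepsilon$, or $V/|V|\to-\omega$.
\item[(ii)] If $u\ge1$ on $B\cap\{r\ge r_*\}$, where $B$ is a ball of radius $\varsigma$ shrinking to $\omega$, then $\varsigma^{n-1}\le C(|V|+\varepsilon)$.
\item[(iii)] There is $\delta=\delta(n,k)\in(0,\frac14)$ such that, if $e^u\le Cr^{-\delta}$, then $|V|\le C\varepsilon$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{comp}]
Let $\hat g=e^{2\phi}g_{z,h}$, $\hat A=A_{\hat g}$ and $\psi=u-\phi$. Then $\hat g\to g_z$ in $C^2$, and
\begin{equation}\label{psi}
f(\hat A+\cM_{\hat g}(\psi))=e^{2\psi},\qquad f(\hat A)=1-\frac{\la V,\theta\ra}{kc_0}+O(|V|^2).
\end{equation}
Fix a small $r_0>0$ and put $T=\sup_{r\ge r_0}|\psi|+|V|+\varepsilon$. There are four steps.

\medskip\noindent\emph{Step 1: a lower barrier.}
Let $\cP=\frac n2f^{ij}(\hat A)\hat\nabla_{ij}$. Its coefficients converge uniformly to those of $\Delta$. By concavity and \eqref{psi},
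\[
-\cP\psi-\Big(\frac{n-2}2+o(1)\Big)|\nabla\psi|^2\ge\frac n2(e^{2\psi}-1)-C|V| .
\]
Hence $\Psi=e^{(n-3)\psi/2}-1$ satisfies $-\cP\Psi\ge-C_1(\Psi^-+|V|)$, where $\Psi^-=\max(-\Psi,0)$. Let
\[
\Psi_0=C_2T(1-r)+(r_*/r)^{n-3}.
\]
If $r_0$ is small and $C_2$ is large, then $-\cP\Psi_0\ge2C_1(\Psi_0+|V|)$ in $\{r_*<r<r_0\}$, and $\Psi\ge-\Psi_0$ on the boundary. On the inner boundary this uses only $\Psi>-1$. An interior maximum of $-\Psi/\Psi_0$ greater than $1$ would contradict the two differential inequalities. Therefore
\begin{equation}\label{low}
\Psi\ge-\Psi_0,\qquad -\cP(\Psi+2\Psi_0)\ge0\qquad\text{in }\{r_*\le r\le r_0\}.
\end{equation}

\medskip\noindent\emph{Step 2: proof of (i).}
Suppose that $\varepsilon/T\to0$. On compact subsets of $\Sn\setminus\{\omega\}$, \eqref{psi} is a linear equation for $\psi/T$ with bounded right side, and its coefficients converge to those of $\Delta+n$. By \eqref{low} and the Harnack inequality, $\psi/T$ is locally bounded. So $(\psi/T,V/T)$ converges to a pair $(\psi_\infty,V_\infty)\ne(0,0)$, and $\psi_\infty\ge-C$. By B\^ocher's theorem,
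\[
-(\Delta+n)\psi_\infty=c\la V_\infty,\theta\ra+M\delta_\omega\quad\text{on }\Sn,\qquad M\ge0 .
\]
Testing with $\theta$ gives $c'V_\infty=-M\omega$ with $c'>0$. If $M=0$, then $V_\infty=0$ and $\psi_\infty$ is a first spherical harmonic with $\int_{S^+}\psi_\infty\theta=0$. Then $\psi_\infty=0$, which is impossible. So $M>0$ and $V/|V|\to-\omega$. This proves (i). It also shows that in every case
\begin{equation}\label{T}
T\le C(|V|+\varepsilon).
\end{equation}

\medskip\noindent\emph{Step 3: proof of (ii).}
Let $d$ be the distance to the center of $B$. For $0<d\le r_0$ we have $\cP d^{1-n}\ge0$. The nonnegative supersolution $\Psi+2\Psi_0$ is at least $1$ on $B$ and on $\{r=r_*\}$. By the maximum principle,
\[
\Psi+2\Psi_0\ge\varsigma^{n-1}\big(d^{1-n}-(r_0/2)^{1-n}\big)\qquad\text{in }\{r>r_*,\ \varsigma<d<r_0/2\}.
\]
At $d=r_0/4$ the left side is at most $CT$, by the Harnack inequality. Now apply \eqref{T}.

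\medskip\noindent\emph{Step 4: proof of (iii).}
Let $J_\mu=\diag(-1-\mu,1,\dots,1)$. Since $n>202k$, we have $J_\mu\in\Gamma_k$ for $-1\le\mu\le200$. Also $\tr J_{n-3}=1$. Put $r_1=r_*^{0.99}$ and $r_2=r_1^{200/202}$. For a small $\varkappa_0=\varkappa_0(n,k)$ define
\[
\varkappa(r)=\varkappa_0\min\{1,\ (r_1/r)^{200},\ r_2^2(r_2/r)^{n-3}\},\qquad \psi_0(r)=\int_r^\infty\varkappa(s)\frac{ds}s .
\]
Take $\delta=\varkappa_0/200$. Then $\psi<\psi_0$ at $r=r_*$ for large index.

Let $t$ be the maximum of $(\psi-\psi_0)/(1-r)$ on $\{r_*\le r\le r_0\}$. We claim that $t\le CT$. If $t>2T$, then $\bar\psi=\psi_0+t(1-r)$ touches $\psi$ from above at an interior point. There $t\le2\psi\le C\log(1/r)$, so $tr$ is small. In a radial frame,
\[
\cM_{\hat g}(\psi)\ge\cM_{\hat g}(\bar\psi)=\frac{\varkappa}{r^2}(J_\mu+\mathcal E)+\frac tr(J_{-1}+\mathcal E),\qquad \mu=-\frac{r\varkappa'}{\varkappa}.
\]
The error $\mathcal E$ is as small as we wish when $\varkappa_0,r_0$ are small and the index is large. At $r=r_1,r_2$ either one-sided derivative may be used.

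If $r\le r_2$, then $J_\mu+\mathcal E$ lies in a compact subset of $\Gamma_k$. If $r\ge r_2$, then $\varkappa/r^2\le\varkappa_0$, and we expand $f$ at $\hat A$ and use $\tr J_{n-3}=1$. In both cases the superadditivity of $f$ gives
\[
c\Big(\frac\varkappa{r^2}+\frac tr\Big)\le e^{2\psi}-f(\hat A)\le2\psi e^{2\psi}+C|V|\le Cr^{-2\delta}\Big(\varkappa\log\frac1r+t\Big)+CT .
\]
For small $r_0$ this proves the claim.

On compact subsets of $\Sn\setminus\{\omega\}$ we have $\psi_0=O(r_2^{n-1})=o(\varepsilon)$. If $\varepsilon/T\to0$, the limit $\psi_\infty$ of Step 2 is therefore bounded above, contrary to $M>0$. Hence $T\le C\varepsilon$.
\end{proof}

\section{Construction of the metric}

In this section we define a perturbation $h$ depending on a large parameter $L$. Put
\[
m=0.51n,\quad N=0.42n,\quad m_1=m-N/4=0.405n,\quad \eta=L^{-1/10},\quad o=(0,L)\in\HH .
\]
Fix a smooth function $\varphi$ with $\varphi(t)=1$ for $t\le\frac12$ and $\varphi(t)=t$ for $t\ge2$, such that $t\varphi'/\varphi$ is nondecreasing. Define
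\[
\rho=L\varphi(|x|/L),\qquad \varrho=L^{1/4}\rho^{3/4},\qquad a=\la x'\ra^{-3}\varphi(|x'|/\varrho)^N\rho^{-m}.
\]
The middle factor of $a$ keeps the Weyl tensor from being too small far from $\{x'=0\}$. Since $N\le m$ and $\varrho\ge L$, we have
\begin{equation}\label{a}
\begin{gathered}
a\le C\la x'\ra^{-3}(\rho/L)^{N/4}\rho^{-m}\le C\rho^{-m_1},\qquad |\partial^ia|\le C_i\la x'\ra^{-i}a,\\
x\cdot\nabla\log a\le-3+3\la x'\ra^{-2}.
\end{gathered}
\end{equation}
We write $\rho(y)$ for $\rho(y,0)$. A family of functions $b$ on $\R^p$, indexed by large $L$, belongs to $\cS^\tau$ if $|\partial^ib|\le C_i\rho^{\tau-i/3}$ for all $i$, with $C_i$ independent of $L$.

\begin{lemma}\label{tube}
There are a function $\Theta>0$ and a unit vector field $Z$ on $\R^p$ such that
\[
\rho^{-m}\Theta\in1+\cS^{-2/3},\qquad Z\in\cS^0,\qquad Z\cdot\nabla\Theta\ge-C\rho^{-1}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{tube}]
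We use the coordinates $(t,\varpi)$, where $t=\log(|y|/L)$ and $\varpi\in(-10,10)^{p-1}$ is a fixed chart for $y/|y|$. Note that $\rho=L$ for $t\le-\log2$. Let $\ell_j=(e^jL)^{-2/3}$.

\medskip\noindent\emph{Step 1: a long tube.}
For $j\ge0$ choose an embedded closed curve $\mathcal C_j$ in the cube, parametrized by arclength, with $i$-th derivative $O(\ell_j^{1-i})$, normal injectivity radius at least $3\ell_j$, and length at least $c\ell_j^{2-p}$. To obtain it, round the corners of a path through all points of a lattice of mesh $C\ell_j$ in a subcube, and close it by an arc through the origin. We use two disjoint subcubes according to the parity of $j$. We arrange that all $\mathcal C_j$ contain the oriented segment $[-1,1]e_1$. In $\{|\varpi|<3\}$ each $\mathcal C_j$ is a single graph over the $e_1$-axis, depending only on the parity of $j$. Outside $\{|\varpi|<2\}$, the curves $\mathcal C_j$ and $\mathcal C_{j+1}$ stay a fixed distance apart.

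Define a curve $(t(s),\varpi(s))$, $s\ge0$, with $|\varpi'|=1$ as follows. For $j=0,1,\dots$ in turn, $\varpi$ runs $[1/(10\ell_j)]$ times around $\mathcal C_j$, from the origin to the origin, while $t$ increases at a constant rate from $j-1$ to $j$. We smooth $t$ near the junctions. In the $j$-th stage each lap gains a height of at least $9\ell_j$, and
\begin{equation}\label{slope}
0\le t'(s)\le C\ell_j^{p-1}.
\end{equation}
Choose a smooth radius $\ell(s)$ with bounded derivatives, lying in $[\ell_{j+2},\ell_{j+1}]$ in the $j$-th stage.

Extend the curve to $-1\le s\le0$ by $\varpi=se_1$, with $t$ increasing from $-3$ to $-1$ and $t\le-\frac32$ for $s\le-\frac14$. For $s\le-\frac12$ let $t=2s-1$. Let $\ell=\ell_1$ on $[-\frac14,0]$, and let $\ell$ grow, as $s$ decreases, to a small constant independent of $L$ on $[-1,-\frac12]$.

Let $e_2(s),\dots,e_{p-1}(s)$ be a parallel orthonormal frame of the normal bundle of $\varpi$. The points
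\[
\Big(t(s)+\zeta_1,\ \varpi(s)+\sum_{i\ge2}\zeta_ie_i(s)\Big),\qquad \zeta\in\R^{p-1},\quad|\zeta|<\ell(s),
\]
form an embedded tube, because different strands over the same value of $\varpi$ are separated in height. In the tube, the $i$-th derivatives of $\zeta/\ell(s)$ with respect to $y$ are $O((\rho\ell)^{-i})=O(\rho^{-i/3})$.

\medskip\noindent\emph{Step 2: the function.}
Put $\tilde t=t-\chi(|\zeta|/\ell)\zeta_1$ in the tube and $\tilde t=t$ elsewhere. Let $\Theta=(L\varphi(e^{\tilde t}))^m$. Then $\Theta=L^m$ for $t\le-0.9$, and $\rho^{-m}\Theta\in1+\cS^{-2/3}$. In the tube $\partial_t=\partial_{\zeta_1}$, so
\[
\partial_t\tilde t=1-\chi-\chi'\frac{\zeta_1^2}{\ell|\zeta|}\ge0 .
\]
Thus $y\cdot\nabla\Theta\ge0$ everywhere. In the core $\{|\zeta|\le\ell/2\}$ we have $\tilde t=t(s)$, and \eqref{slope} gives
\[
|\nabla\Theta|\le C\rho^{m-1-2(p-1)/3}\le C\rho^{-1}.
\]

\medskip\noindent\emph{Step 3: the vector field.}
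Choose a smooth $O(\varpi)\in SO(p)$ with $Oe_1=y/|y|$. Choose a smooth map $\Sigma:\R^{p-1}\to\mathbb S^{p-1}$ of degree $\pm1$ which equals $e_1$ outside the ball of radius $\frac14$. For $t\ge-\frac52$ put $Z=O\Sigma(\zeta/\ell)$ in the tube and $Z=y/|y|$ outside it.

The tube crosses the sphere $\{t=-\frac52\}$ once and transversally. So for one choice of the sign, $Z$ has degree zero on this sphere. Near the sphere $Z$ is a fixed function of $y/L$. By Hopf's theorem it extends to the inner ball as a fixed smooth unit field of $y/L$. Wherever $Z\ne y/|y|$ we have $|\nabla\Theta|\le C\rho^{-1}$, and the lemma follows.
\end{proof}

By \eqref{kappa} we can choose $\vartheta_j\in\cS^0$ with $\kappa(\vartheta_j(y))=Z_j(y)$. For $b\in1+\cS^{-1/3}$ define
\begin{equation}\label{h}
h=\eta^2a(x)\,b(y)\sum_{j=1}^pG_j\big(y_j/\eta,\vartheta_j(y)\big).
\end{equation}
By \eqref{a} and (O1),
\begin{equation}\label{Weyl}
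|\partial^ih|\le C_i\eta^{2-i}a,\qquad |W'(h)|^2=\alpha_*a^2\Big(1+O\big(\eta\la x'\ra^{-1}+\rho(y)^{-1/3}\big)\Big).
\end{equation}
Since $v_o\asymp\rho^2/L$, we get $|\nabla^ih|_{g_o}\le C\rho^{2i-m_1}$. As $2[n/5]<m_1$, the metric $g_{o,h}$ extends across $\infty$, and
\begin{equation}\label{close}
g_{o,h}\in C^{[n/5]}(\Sn)\cap C^\infty(\R^n),\qquad \|g_{o,h}-g_o\|_{C^{[n/5]}(g_o)}\to0\quad\text{as }L\to\infty .
\end{equation}

It remains to choose $b$. For $y\in\R^p$ let $h_y=\chi\big(10|x-(y,0)|/\rho(y)\big)h$. Let $H_{\eta,y}$ be the profile \eqref{profile} with $t_j=0$ and the constant phases $\vartheta_j(y)$.

\begin{lemma}\label{tune}
For large $L$, the function $\lambda\mapsto E_{(y,0,\lambda)}(h_y)$ has a unique critical point $\lambda(y)$ near $\lambda_0$. Let $\Phi(y)$ be its critical value. One can choose $b\in1+\cS^{-1/3}$ so that, for a constant $e_*\asymp1$,
\begin{equation}\label{Phi}
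\nabla\Phi=e_*\nabla(\Theta^{-2})+O(\rho^{-2m-n}).
\end{equation}
Moreover, for $z$ at bounded distance from $(y,0,\lambda_0)$,
\begin{equation}\label{freeze}
\|\rho(y)^mh_y-H_{\eta,y}\|_4\le C\rho(y)^{-1/3},\qquad \|H_{\eta,y}\|_4\le C .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{tune}]
The perturbation $h_y$ is linear in $b$. Let $b\in\cS^\tau$ and translate $(y,0)$ to the origin. The functions $\psi_{jl}$ of (O2) for $\rho(y)^mh_y$ become
\[
\eta^2\exp\big(\sqrt{-1}\,\nu_l(x_j+y_j)/\eta\big)\Big[\la x'\ra^{-3}b(y)\exp\big(\sqrt{-1}\,\vartheta_j(y)\big)+\mathsf r_j(x,y)\Big].
\]
On the support of the cutoff we have $\rho\asymp\rho(y)$ and $|x'|/\varrho\le C|x|^{1/4}$. So the mean value theorem gives
\[
|\partial_x^{i}\partial_y^{i'}\mathsf r_j|\le C\rho(y)^{\tau-(1+i')/3}\la x\ra^{1+N/4}.
\]
Since $4(5+N/4)<n$, the part of the perturbation formed with $\partial_y^{i'}\mathsf r_j$ has $W^{2,4}$ norm $O(\rho(y)^{\tau-(1+i')/3})$. This proves \eqref{freeze}.

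By (O2), the rapidly varying factors $\exp(\sqrt{-1}\,\nu_ly_j/\eta)$ may be dropped from $E$. Hence
\[
\rho^{2m}E_{(y,0,\lambda)}(h_y)=e_\eta(\lambda)\,b^2+\mathcal R(b,b),\qquad e_\eta(\lambda)=E_{(0,0,\lambda)}(H_\eta).
\]
Here $e_\eta$ does not depend on the phases. The symmetric bilinear map $\mathcal R$ and its $\lambda$-derivatives send $\cS^\tau\times\cS^{\tau'}$ to $\cS^{\tau+\tau'-1/3}$. By Lemma \ref{ridge}, $e_\eta$ has a uniformly nondegenerate critical point $\lambda_\eta\to\lambda_0$. Put $e_*=e_\eta(\lambda_\eta)$. For $b\in1+\cS^{-1/3}$ the implicit function theorem gives $\lambda(y)\in\lambda_\eta+\cS^{-1/3}$, and
\[
\mathcal T[b]:=e_*^{-1}\rho^{2m}\Phi-b^2\in\cS^{-1/3}.
\]
Since $\lambda(y)$ is a critical point, the derivative of $e_*\mathcal T$ in a direction $\dot b\in\cS^\tau$ is
\[
2\big(e_\eta(\lambda(y))-e_*\big)b\,\dot b+2\mathcal R(b,\dot b)\in\cS^{\tau-1/3}.
\]
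Now define $b_0=1$ and $b_{i+1}=(\rho^{2m}\Theta^{-2}-\mathcal T[b_i])^{1/2}$. By induction, $b_{i+1}-b_i\in\cS^{-(i+1)/3}$. For $b=b_i$ we have $\rho^{2m}(\Phi-e_*\Theta^{-2})=e_*(b_i^2-b_{i+1}^2)$. So $b=b_{3n}$ satisfies \eqref{Phi}.
\end{proof}

From now on $h$ is given by \eqref{h} with this $b$.

\section{Lower bound for the reduced vector field}

In this section $L\to\infty$ along a sequence. We consider $z\in\HH$ and $\omega\in\Sn$ such that
\begin{equation}\label{ray}
\text{$o$ stays at bounded distance from the geodesic ray from $z$ to $\omega$.}
\end{equation}
As before, $r$ is the $g_z$-distance to $\omega$. Put $D=\lambda+|x-\xi|$ and
\begin{gather*}
R=(L^2+|\xi|^2+\lambda^2)^{1/2},\qquad \Lambda=1+|\xi'|+\lambda,\qquad \varrho_z=L^{1/4}R^{3/4},\\
w=w(z)=\lambda^2\Lambda^{-3}(1+\Lambda/\varrho_z)^NR^{-m},\qquad F(z)=\int a^2v_z^{4-n}dx .
\end{gather*}
The number $w$ is the size of the curvature of $h$ as seen from $z$. It satisfies $w\le R^{-0.4n}$. We have $\cosh\dist(o,z)=R^2/(2L\lambda)$. With $s=e^{-\dist(o,z)}$, condition \eqref{ray} gives $v_z/v_o\asymp s/(s+r)^2$, that is,
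\begin{equation}\label{sr}
s\asymp\frac{L\lambda}{R^2},\qquad s+r\asymp\frac{\lambda\rho}{RD}.
\end{equation}

\begin{lemma}\label{weight}
We have $F\asymp w^2$ and, for $K\ge1$,
\begin{gather}
\int\la x'\ra^{-1}a^2v_z^{4-n}dx\le C\Lambda^{-1}w^2,\qquad \int_{D\ge K\lambda}a^2v_z^{4-n}dx\le CK^{-2}w^2,\label{tail}\\
av_z^2\le CR^3w\,(s+r)^{-N-4}(1+\rho/R)^{-2}.\label{point}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{weight}]
For $i=0,1$, the average of $\la x'\ra^{-i}a^2$ over $B_\lambda(\xi)$ is comparable to $\Lambda^{-i}\lambda^{-4}w^2$. The lower bound holds because $\la x'\ra\asymp\Lambda$ and $\rho\asymp R$ on a fixed portion of the ball. If $\lambda\le\rho(\xi)/10$, then $\rho\asymp R$ on the whole ball, and the upper bound follows from $q>7$. Otherwise $\lambda\asymp\Lambda\asymp R$, and it follows from the first inequality in \eqref{a} and $2m_1+7<n$.

Next, $w(\xi,K\lambda)\le K^{N+2}w(\xi,\lambda)$. So the region $D\asymp K\lambda$ contributes at most $CK^{2N+8-n}\Lambda^{-i}w^2$ to $\int\la x'\ra^{-i}a^2v_z^{4-n}dx$. Summing over dyadic $K$ gives $F\asymp w^2$ and \eqref{tail}.

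Where $R/10\le\rho\le10R$, we have $s+r\asymp\lambda/D$ and $|x'|\le\Lambda D/\lambda$. Hence $av_z^2\le C\Lambda^3w(D/\lambda)^{N+4}$. Elsewhere $D\asymp R+\rho$, and \eqref{a} gives
\[
av_z^2\le CR^3w\,(R/\lambda)^{N+4}(R/\rho)^{m_1}(1+\rho/R)^4 .
\]
Since $6\le m_1\le N+4$, these bounds and \eqref{sr} imply \eqref{point}.
\end{proof}

When $\lambda/\eta\to0$ we first change coordinates. Let $\xi_0=\xi+o(\lambda)$. Take a diffeomorphism $\Xi(x)=x+\chi(|x-\xi_0|/\eta)P(x)$, with $P$ a quadratic polynomial vanishing at $\xi_0$, such that $\Xi^*(e^h)$ is Euclidean to first order at $\xi_0$. The linear and quadratic coefficients of $P$ are $O(\eta^2a(\xi))$ and $O(\eta a(\xi))$. We replace $h$ by the trace-free part of $\log\Xi^*(e^h)$. This does not change $h$ outside $B_\eta(\xi_0)$, and it preserves the first bound in \eqref{Weyl}. The new $h$ has zero $1$-jet at $\xi_0$, and $|W'(h)(\xi_0)|\asymp a(\xi)$.

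With this convention we always have $|\partial^ih|\le Ca\min(\eta,D)^{2-i}$ for $i\le3$. Since $v_z\asymp D^2/\lambda$, it follows that
\begin{equation}\label{jets}
\sum_{i\le2}|\nabla^ih|_{g_z}\le Cav_z^2,\qquad |\nabla^3h|_{g_z}\le CR^2(D/\lambda)^2av_z^2 .
\end{equation}
In particular $\|h\|_2\le Cw$.

We call the sequence $z$ \emph{critical} if $(\xi',\lambda)\to(0,\lambda_0)$, and \emph{noncritical} if it has no critical subsequence. Put $r_*=R^{-1.7}$ in the critical case and $r_*=w^{2.2/n}$ in the noncritical case. Let
\[
h^*=(1-\chi(r/r_*))h,\qquad \varepsilon=r_*^{0.95n}.
\]

\begin{proposition}\label{lower}
We have $h^*\to0$ in $C^3(g_z)$. Along a subsequence, the vector $V$ which Lemma \ref{LS} assigns to $h^*$ satisfies
\[
|V|\le Cw^2,\qquad \varepsilon=o(|V|).
\]
If moreover $V/|V|+\omega\to0$, then
\begin{equation}\label{bad}
1+|\xi'|\le C\lambda,\qquad \lambda\le C\varrho_z .
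\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{lower}]
We treat the noncritical case in Steps 1 and 2, and the critical case in Step 3.

\medskip\noindent\emph{Step 1: reduction to $\nabla E$.}
By \eqref{sr}, \eqref{point}, \eqref{jets} and $R\le w^{-2.5/n}$,
\[
\|h^*\|_{C^3}\le CR^5w\,r_*^{-N-9}\le w^{0.05},\qquad \|h-h^*\|_2\le CR^3w\,r_*^{n/2-N-6}\le w^{1.05}.
\]
Write $E=E_z(h)$. Lemmas \ref{LS} and \ref{grad} give $V=\nabla E+O(w^{2.05})$ and $|\nabla E|\le Cw^2$. Also $\varepsilon=w^{2.09}$. So it suffices to prove that $|\nabla E|\ge cw^2/R$, and that $\nabla E/|\nabla E|$ stays away from $-\omega$ when \eqref{bad} fails.

If $\dist(o,z)\to\infty$, then \eqref{ray} gives
\begin{equation}\label{omega}
-\omega=\nabla_z\log(R^2/\lambda)+o(1).
\end{equation}
In particular $\omega=\lambda\partial_\lambda+o(1)$ when $\lambda/R\to0$. In that situation the bound $\lambda\partial_\lambda E\ge cw^2$ proves both assertions.

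\medskip\noindent\emph{Step 2: the noncritical case.}
Suppose first that $\lambda/\eta$ is bounded. By \eqref{tail} and \eqref{jets}, $w^{-1}h(\xi+\lambda x)$ converges in $W^{2,2}(g_{(0,1)})$. If $\lambda/\eta\to0$, the limit is a homogeneous quadratic polynomial with nonzero Weyl tensor. Its energy at $(0,\lambda)$ is a positive multiple of $\lambda^4$. Otherwise the limit is a nonzero multiple of a wave as in Lemma \ref{mono}. In both cases $\lambda\partial_\lambda E\ge cw^2$.

Now let $\lambda/\eta\to\infty$. Then $\|h\|_{W^{1,2}}\le Cw\eta/\lambda$, and \eqref{Weyl} and \eqref{tail} give
\begin{equation}\label{hom}
|\nabla E-\alpha\alpha_*\nabla F|\le C\frac\eta\lambda w^2+C\int\rho(y)^{-1/3}a^2v_z^{4-n}dx=o(w^2).
\end{equation}
By \eqref{tail}, the rescaled weights $\mu(x)=w^{-2}\lambda^4a(\xi+\lambda x)^2$ converge in $L^1(v_{(0,1)}^{4-n}dx)$ to the limits named below. Let $Y=\xi\cdot\partial_\xi+\lambda\partial_\lambda$, whose hyperbolic length is at most $R/\lambda$. If $\lambda\to\infty$, then \eqref{a} and \eqref{tail} give
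\begin{equation}\label{dil}
YF=\int(4+2x\cdot\nabla\log a)\,a^2v_z^{4-n}dx\le(-2+o(1))F .
\end{equation}
There are three cases.
\begin{itemize}
\item \emph{$\lambda/R\to0$ and \eqref{bad} fails.} If $\lambda/\Lambda\to0$, the limit of $\mu$ is a positive constant. Otherwise $\lambda\asymp\Lambda$ and $\lambda/\varrho_z\to\infty$, and the limit is $c|x'+x'_0|^{2N-6}$ for some $x_0'$. Both limits are convex. Hence $\lambda\partial_\lambda F\ge(4-o(1))F$, and $\lambda\partial_\lambda E\ge cw^2$.

\item \emph{$\lambda\asymp R$.} Then $Y$ is bounded, and $YE\le-cw^2$ by \eqref{hom} and \eqref{dil}. If \eqref{bad} fails, then $R/L\to\infty$, and \eqref{omega} gives $\la Y,-\omega\ra\to1$. So $\nabla E/|\nabla E|$ stays away from $-\omega$.

\item \emph{$\lambda/R\to0$ and \eqref{bad} holds.} If $\lambda$ is bounded, Lemma \ref{ridge} gives $|\nabla F|\ge cw^2$, because $z$ is noncritical. If $\lambda\to\infty$ and $\lambda/\varrho_z\to0$, the limit of $\mu$ is $c|x'+x_0'|^{-6}$. The corresponding limit of $F/w^2$ is homogeneous of degree $-2$ about a boundary point, so again $|\nabla F|\ge cw^2$. Finally let $\lambda\asymp\varrho_z$. Then \eqref{dil} gives $|\nabla F|\ge cw^2\lambda/R$, and $\lambda/R\ge cR^{-1/4}$. We have $\rho(y)\asymp R$ on $\{D\le cR\}$. By \eqref{tail}, the error in \eqref{hom} is therefore at most $C(R^{-1/3}+\lambda^2/R^2)w^2=o(w^2\lambda/R)$. So $|\nabla E|\ge cw^2\lambda/R$.
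\end{itemize}

\medskip\noindent\emph{Step 3: the critical case.}
Let $y=\bar\xi$. Then $R\asymp\rho(y)$, $w\asymp R^{-0.51n}$ and $\varepsilon=R^{-1.615n}$. By \eqref{sr}, $\rho\ge cR^{0.3}$ on the support of $h^*$. Since $a\le C\rho^{-m_1}$ and $v_z\le C(R+\rho)^2$, both $h^*$ and $h_y$ tend to zero in $C^3(g_z)$.

By \eqref{sr} again, $\tilde h=h^*-h_y$ is supported in $\{D\ge cR\}$, a set of $g_z$-volume $O(R^{-n})$. Moreover
\[
\|\tilde h\|_2^2\le Cr_*^{-4}\int_{D\ge cR}\rho^{-2m_1}v_z^{4-n}dx\le CR^{15-2m_1-n}\le CR^{-1.8n}.
\]
Hence
\[
\|\tilde h\|_{4/3}\le CR^{-1.15n},\qquad \|\tilde h\|_3\le CR^{-0.6n},\qquad \|\tilde h\|_4^4\le CR^{-1.8n}.
\]
Also $\|h_y\|_4\le Cw$ by \eqref{freeze}. Keep $y$ fixed and put $e(z')=E_{z'}(h_y)$. Lemma \ref{LS} gives $V=\nabla e(z)+V_3(h_y)+O(R^{-1.6n})$. Since $R^{-1/3}=o(\eta)$, \eqref{freeze} turns this into
\begin{equation}\label{Vcrit}
V=\nabla e(z)+\rho(y)^{-3m}V_3(H_{\eta,y})+o(\eta w^3).
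\end{equation}
In particular $|V|\le Cw^2$. We claim that $|V|\ge c\eta w^3$, which will finish the proof.

We may assume that $|V|\le w^3$, so that $|\nabla e(z)|\le Cw^3$. The function $e$ is even in $\xi'$. On the slice $\{\bar\xi=y\}$ it therefore has the critical point $z_y=(y,0,\lambda(y))$. By Lemma \ref{ridge} and \eqref{freeze}, this point is uniformly nondegenerate for $e/w^2$. Thus $|z-z_y|\le Cw$.

At $z_y$ we have $\partial_{\xi'}\partial_{\bar\xi}e=0$ by evenness. By (O2), $E_{z'}(H_{\eta,y})$ does not depend on $\bar\xi$ when $\xi'=0$. So \eqref{freeze} gives $\partial_\lambda\partial_{\bar\xi}e(z_y)=O(R^{-1/3}w^2)$. By Taylor's formula,
\[
\partial_{\bar\xi}e(z)=\partial_{\bar\xi}e(z_y)+O(R^{-1/3}w^3)+O(w^4).
\]
The vectors $\partial_{\bar\xi}e(z_y)$ and $\nabla\Phi(y)$ differ only by the term in which $\partial_y$ falls on the cutoff in $h_y$. This term pairs $h_y$ with a perturbation satisfying the same bounds as $\tilde h$, so it is $O(R^{-1.6n})$.

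Now we take the component of \eqref{Vcrit} along $Z(y)$. Using \eqref{Phi}, Lemma \ref{drift} and $\kappa(\vartheta_j)=Z_j$, we find
\[
\Big\la V,\sum_jZ_j\partial_{\xi_j}\Big\ra=-2e_*\Theta^{-3}\,Z\cdot\nabla\Theta-\eta\,\gamma(z)\rho^{-3m}|Z|^2+o(\eta w^3).
\]
Here $\gamma(z)\ge c$, since $\gamma$ does not depend on $\bar\xi$. By Lemma \ref{tube}, $|Z|=1$ and the first term is at most $Cw^3/R=o(\eta w^3)$. So the left side is at most $-c\eta w^3$, and the claim follows.
\end{proof}

\section{Nonexistence of solutions}

In this section we prove Theorem \ref{main}. We need two known results.
\begin{itemize}
\item \emph{Local estimates} (Guan--Wang \cite{GW2}; see also Chen \cite{C}). Let $u\le K$ solve \eqref{eq} on a coordinate ball $B_2$, on which $g$ and $g^{-1}$ are bounded in $C^{10}$. Then $|\nabla u|+|\nabla^2u|\le C$ on $B_1$, where $C$ depends only on $n,k,K$ and these bounds.
\item \emph{Liouville theorem} (Li--Li \cite[Theorem 1.3]{LL2}). Every $C^2$ metric on $\R^n$ which is conformal to $|dx|^2$ and satisfies \eqref{eq} is one of the metrics $g_z$.
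\end{itemize}
By elliptic regularity, a $C^2$ solution on a $C^{10}$ background is $C^4$, so the local estimates apply to it. If $u$ is also bounded below at one point, the Evans--Krylov theorem gives $C^{2,\alpha}$ bounds.

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{close}, it suffices to show that the class of $g_{o,h}$ contains no $C^2$ metric of constant $\sigma_k$ when $L$ is large. Suppose that such metrics $g$ exist along a sequence $L\to\infty$. For $z\in\HH$ write
\[
g=e^{2u_z}g_{z,h},\qquad u_z=u_o+\log(v_z/v_o).
\]
At a maximum point $x_1$ of $u_o$ we have $A_g>0$. So the constant is positive, and $g$ is admissible by continuity. After scaling, $g$ satisfies \eqref{eq}. Evaluating at $x_1$ also gives $s_1:=e^{-u_o(x_1)}\le2$.

\medskip\noindent\emph{Step 1: bubbles.}
We call a sequence $(z,\omega)$ a \emph{bubble} if it satisfies \eqref{ray} and $u_z\to0$ in $C^2_{loc}(\Sn\setminus\{\omega\},g_z)$. If $\lambda/\eta\to0$, we pull $g$ back by the diffeomorphism $\Xi$ of Section 5. This keeps it a bubble.

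We can move $z$ by a distance $o(1)$ so that $\int_{S^+}u_z\theta=0$. Indeed, as a function of the new center, this integral converges locally uniformly to a map which has a nondegenerate zero at the old center. Then Proposition \ref{comp} applies to $h^*$. Combining it with Proposition \ref{lower}, we obtain the following for every bubble.
\begin{itemize}
\item[(a)] It satisfies \eqref{bad}. In particular $\lambda\ge c$ and $w\le CR^{-m}$.
\item[(b)] If $u_z\ge1$ on a $g_z$-ball of radius $\varsigma$, then $\varsigma^{n-1}\le CR^{-2m}$. (Such a ball necessarily shrinks to $\omega$.)
\item[(c)] The bound $e^{u_z}\le Cr^{-\delta}$ does not hold.
\end{itemize}

If $s_1\not\to0$, the two results above show that $u_z\to0$ in $C^2(\Sn)$ for some $z$ at bounded distance from $o$. This contradicts (c). Hence $s_1\to0$.

Let $d$ be the chordal distance of $g_o$. Let $z(x_0,s)$ be the point at signed distance $\log(1/s)$ from $o$ on the geodesic toward $x_0$. For bounded $s$,
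\begin{equation}\label{vz}
\frac{v_o}{v_{z(x_0,s)}}\asymp\frac s{(s+d(\cdot,x_0))^2}.
\end{equation}
Suppose that $s=e^{-u_o(x_0)}\to0$, and that $e^{u_o}\le4/s$ on a ball about $x_0$ whose radius is much larger than $s$. Then the local estimates and the Liouville theorem give a bubble at bounded distance from $z(x_0,s)$, with $\omega$ antipodal to $x_0$. In particular there is a bubble $z_1$ at bounded distance from $z(x_1,s_1)$. We denote its parameters by $\lambda_1,R_1$.

\medskip\noindent\emph{Step 2: a second point.}
Put $\tau=1-\delta/2$ and $U=-2\log d(\cdot,x_1)$. Let $x_2$ be a maximum point of $u_o-\tau U$, and set $d_2=d(x_2,x_1)$ and $s_2=e^{-u_o(x_2)}$. The metric $e^{2U}g_o$ is flat, so
\[
\tfrac12I+\cM_{g_o}(\tau U)=\frac{1-\tau}2I+\frac{\tau(1-\tau)}2|\nabla U|^2\diag(-1,1,\dots,1).
\]
After multiplication by $d(\cdot,x_1)^2$, this lies in a compact subset of $\Gamma_k$. By \eqref{close} the same is true with $g_{o,h}$ in place of $g_o$. Evaluating \eqref{eq} at $x_2$ therefore gives
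\[
s_1\le s_2\le Cd_2 .
\]

Suppose that $d_2\le Cs_1$. Then the choice of $x_1$ and $x_2$ gives $e^{u_o}\le Cs_1^{2\tau-1}(s_1+d)^{-2\tau}$, where $d=d(\cdot,x_1)$. By \eqref{vz} and \eqref{ray} we have $(s_1+d)(s_1+r)\asymp s_1$. Hence
\[
e^{u_{z_1}}\le C\Big(\frac{s_1+d}{s_1}\Big)^{\delta}\le Cr^{-\delta},
\]
contrary to (c). Thus $d_2/s_1\to\infty$.

\medskip\noindent\emph{Step 3: the interaction is too strong.}
On the ball of radius $d_2/2$ about $x_2$ we have $e^{u_o}\le4/s_2$. By the local gradient estimate, $e^{u_o}\ge c/s_2$ on the ball of radius $cs_2$. Since $g$ has positive scalar curvature, $e^{(n-2)u_o/2}$ is a supersolution for the conformal Laplacian of $g_{o,h}$. By \eqref{close}, the Green function of this operator is uniformly comparable to $d^{2-n}$. With $z_2=z(x_2,s_2)$, the maximum principle and \eqref{vz} give $e^{u_o}\ge c\,v_o/v_{z_2}$. Equivalently,
\[
e^{u_{z_1}}\ge c\,v_{z_1}/v_{z_2}.
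\]
Let $K=e^{\dist(z_1,z_2)}$. Then $K\asymp d_2^2/(s_1s_2)\to\infty$, and $u_{z_1}\ge1$ on a $g_{z_1}$-ball of radius $cK^{-1/2}$.

We claim that $K\le CR_1^2$. If $s_2\asymp d_2$, then $K\le C/s_1\le CR_1^2$ by \eqref{sr} and (a). Otherwise $s_2/d_2\to0$, and by Step 1 there is a bubble at bounded distance from $z_2$. Its parameters satisfy $\lambda_2\ge c$ by (a). Since $s_2\ge s_1$, \eqref{sr} gives $R_2^2/\lambda_2\le CR_1^2/\lambda_1$. Hence
\[
K\le C\,\frac{R_1^2+R_2^2}{\lambda_1\lambda_2}\le CR_1^2 .
\]
This proves the claim. Now (b) yields $R_1^{1-n}\le CR_1^{-1.02n}$. This is impossible, because $R_1\ge L\to\infty$.
\end{proof}

We end with the consequence for smooth metrics.

\begin{corollary}\label{cor}
Let $n,k$ be as in Theorem \ref{main}. There are smooth metrics $g_j$ on $\Sn$ with $A_{g_j}\ge\frac14I$, converging in $C^{[n/5]}$ to a metric which is not lcf, such that every solution $u$ of \eqref{eq} with background $g_j$ satisfies $\max u\ge j$.
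\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor}]
Approximate the metric $g$ of Theorem \ref{main} by smooth metrics $g_j$. By \eqref{Weyl}, $g$ is not lcf. Suppose that infinitely many $g_j$ had solutions with a common upper bound. Their maxima are bounded below by the maximum principle. By the local estimates, a subsequence would converge in $C^2$ to a solution for $g$, which is impossible. The corollary follows by passing to a subsequence.
\end{proof}

\end{document}
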